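\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\cR}{\mathcal R}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cB}{\mathcal B}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title{\bf Flattening of CR singular points by the Frobenius theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The question treated in this paper is when a real submanifold
$M\subset\C^{n+1}$ of codimension two can be mapped, near a CR singular
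point, into the hyperplane $\C^n\times\mathbb R$ by a holomorphic change of
coordinates. Huang and Yin [HY] answered it for $n\ge2$ under conditions on
the Bishop invariants, and deduced that the local hull of holomorphy is real
analytic. We give a short proof of their theorems. It treats formal and
holomorphic flattening together and needs no condition on the Bishop
invariants.

Recall that $x\in M$ is a \emph{CR point} if $\dim T^{(1,0)}M$ is constant
near $x$, and a \emph{CR singular point} otherwise. The study of CR singular
points began with Bishop [Bis]. For a real analytic surface in $\C^2$ near an
elliptic point, flattening and the structure of the hull were established
through the work of Kenig--Webster [KW], Moser--Webster [MW] and
Huang--Krantz [HK]. We refer to Gong--Stolovitch [GS] for a recent survey.

Near a CR singular point, which we take to be the origin, $M$ is a graph
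\begin{equation}\label{graph}
w=\rho(z,\bar z)=O(|z|^2),\qquad (z,w)\in\C^n\times\C .
\end{equation}
We write $q$ for the quadratic part of $\rho$ and
$\cB=\big(\rho_{z_j\bar z_k}(0)\big)_{1\le j,k\le n}$. The singular points
considered in [HY] are those for which
\begin{equation}\label{bishop}
q=\sum_{j=1}^n\big(|z_j|^2+\lambda_j(z_j^2+\bar z_j^2)\big),
\qquad 0\le\lambda_j<\infty ,
\end{equation}
so that $\cB$ is the identity matrix. The Bishop invariant $\lambda_j$ is
elliptic if $\lambda_j<\frac12$ and parabolic if $\lambda_j=\frac12$.

\begin{defn}
A CR point $x\in M$ is \emph{non-minimal} if it lies on a CR submanifold
$S\subset M$ of smaller dimension and of the same CR dimension as $M$ near
$x$. We say that $M$ can be \emph{holomorphically flattened} at $0$ if a
local biholomorphism maps it into $\{\Im w=0\}$.
\end{defn}

For $n\ge2$, non-minimality of the CR points is necessary for flattening, as
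was observed by Dolbeault--Tomassini--Zaitsev [DTZ] and Lebl [Le]. Our main
results say that it is sufficient as soon as $\cB$ has rank at least two.

\begin{thm}\label{formal}
Let $M$ be a smooth submanifold defined by \eqref{graph}, with
$\operatorname{rank}\cB\ge2$. Assume that the CR points of $M$ near $0$ are
non-minimal. Then for every $N\ge3$ there is a local biholomorphism
$(z,w)\mapsto(z,g(z,w))$ fixing $0$ which maps $M$ to a graph
$w=\rho'(z,\bar z)=O(|z|^2)$ with $\Im\rho'=O(|z|^N)$. If $q$ is real valued,
one can take
\begin{equation}\label{special}
g=w+O(|z|^3+|z||w|+|w|^2).
\end{equation}
\end{thm}

\begin{thm}\label{holo}
Let $M$ be a real analytic submanifold defined by \eqref{graph}, with
$\operatorname{rank}\cB\ge2$. Then $M$ can be holomorphically flattened at
$0$ if and only if its CR points near $0$ are non-minimal. In that case the
flattening map can be taken of the form $(z,g(z,w))$, with \eqref{special}
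if $q$ is real valued.
\end{thm}

As in [HK], the hull of holomorphy of a compact set is the intersection of
its Stein neighborhoods.

\begin{thm}\label{hull}
Let $n\ge2$ and let $M$ be a real analytic submanifold defined by
\eqref{graph} and \eqref{bishop}, whose CR points near $0$ are non-minimal.
Write $M$ as $w=G(z,\bar z)$, with $G$ real, in the coordinates of Theorem
\ref{holo}. Then the hull of holomorphy of every sufficiently small compact
neighborhood of $0$ in $M$ coincides near $0$ with
$$\widehat M=\{\Im w=0,\ \Re w\ge G(z,\bar z)\}.$$
This is a real analytic Levi-flat hypersurface with real analytic boundary
$M$. It is foliated by the complex hypersurfaces $\{w=s,\ G<s\}$,
$s\in\mathbb R$, which move transversally to $T_0M=\{w=0\}$.
\end{thm}

For $q$ as in \eqref{bishop}, Theorem \ref{formal} with one non-parabolic
invariant, and Theorems \ref{holo} and \ref{hull} with one elliptic
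invariant, are Theorems 1.2, 1.3 and 1.4 of [HY]. There the formal statement
is proved by a normal form, several inductions on Taylor coefficients and the
evaluation of determinants. Convergence is then obtained from Bishop discs
and [HK]. In the published version, [HY1] proves the holomorphic statements
by a geometric argument and [HY2] contains the formal theory.

Fang and Huang [FH] combined these two methods. They proved Theorem
\ref{hull}, and they proved Theorem \ref{holo} for $\det\cB\ne0$ except when
$n=2$ and, in suitable coordinates,
\begin{equation}\label{exceptional}
q=|z_1|^2-|z_2|^2+\lambda(z_1^2+\bar z_1^2+z_2^2+\bar z_2^2),
\qquad\lambda\ge\tfrac12 .
\end{equation}
In this case there is no elliptic direction along which to attach discs.
Theorem \ref{holo} includes \eqref{exceptional}, which to our knowledge had
remained open (see [LNR, \S6] and [GS]). The bound on the rank cannot be
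lowered: $w=z_1\bar z_2$ is non-minimal at its CR points and cannot be
flattened even to second order [FH, Example 3.3].

We now describe the proof. Non-minimality gives an integrable one-form
$\omega=\db\rho+u\,\p\bar\rho$ on $M$, where $u$ is a quotient of two power
series (\S2). The main point is that $u$ has no pole. This follows from one
identity for an Euler operator, equation \eqref{euler} in \S3. The form
$\omega$ can then be written as $dw+\sum A_j\,dz_j$ with CR coefficients, and
these extend holomorphically. So, although $\omega$ vanishes at $0$ as a form
on $M$, it is the restriction of a \emph{nowhere vanishing} integrable form
on $\C^{n+1}$. The classical Frobenius theorem now supplies the flattening
coordinate (\S4). The three theorems are deduced in \S5.

Some of these ingredients are known. Expressing non-minimality through
brackets of CR vector fields is the starting point of [HY] and [FH]. That a
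real first integral yields a flattening goes back to [MW] for surfaces. It is
used in [Le] at CR points, and by Lebl--Noell--Ravisankar [LNR, \S6] at CR
singular points, where the existence of the first integral is a hypothesis.
The convergent case of our extension lemma, Lemma \ref{extension}, is
contained in [LNR, Theorem 1.1]. We include a short proof, by repeated use of
the simplest case of de Rham's division lemma, which also covers formal
series. What we add is Lemma \ref{nopole} and the resulting extension of the
foliation to the ambient space. No result of the papers cited above is used
in the proofs.

\section{A consequence of non-minimality and statement of Theorem
\ref{series}}

Let $M$ be defined by \eqref{graph} with $\operatorname{rank}\cB\ge2$. For row
vectors $v_1,v_2\in\C^n$, the determinant
$\det(v_j\cB\bar v_k^{\,t})_{1\le j,k\le2}$ is a nonzero polynomial in
$(v_1,v_2,\bar v_1,\bar v_2)$, so it is nonzero for some $v_1,v_2$. After a
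linear change of $z$ we may therefore assume that
\begin{equation}\label{minor}
\det\big(\rho_{z_j\bar z_k}(0)\big)_{1\le j,k\le2}\ne0 .
\end{equation}
Such a change does not affect the statements to be proved.

We use $z$ as coordinates on $M$. The operators $\p,\db$ and the types of
forms and vectors refer to these coordinates. Put
$$\eta_j=\frac{\p\bar\rho}{\p z_j},\qquad
\alpha=\p\bar\rho=\sum_{j=1}^n\eta_j\,dz_j,\qquad
\beta=\db\rho=\bar\alpha .$$
Since $dw=\p\rho+\beta$ on $M$, the space $T^{(0,1)}M$ consists of the
$(0,1)$-vectors killed by $\beta$. The zero set of $\beta$ is nowhere dense
near $0$ by \eqref{minor}. Hence the CR points are those where $\beta\ne0$,
and there
$$T^{(1,0)}M\oplus T^{(0,1)}M=\ker\alpha\cap\ker\beta$$
has rank $2n-2$. By \eqref{minor} there are unique combinations $X_1,X_2$ of
$\p/\p\bar z_1$ and $\p/\p\bar z_2$, with smooth coefficients, such that
$X_j\eta_k=\delta_{jk}$ for $j,k=1,2$. Define
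\begin{equation}\label{fields}
\begin{gathered}
\xi_j=X_j\rho,\qquad b=\eta_1\xi_1+\eta_2\xi_2,\\
Y=\xi_2X_1-\xi_1X_2,\qquad
L=\eta_2\frac{\p}{\p z_1}-\eta_1\frac{\p}{\p z_2}.
\end{gathered}
\end{equation}
Both $Y$ and $L$ are killed by $\alpha$ and $\beta$. Since $Y\eta_1=\xi_2$ and
$Y\eta_2=-\xi_1$, we have
\begin{equation}\label{levi}
\alpha([L,Y])=-\eta_1Y\eta_2+\eta_2Y\eta_1=b .
\end{equation}

If $M$ is real analytic, let $\cR=\C\{z,\bar z\}$ and $\cO=\C\{z,w\}$ be the
rings of convergent power series. If $M$ is only smooth, let
$\cR=\C[[z,\bar z]]$ and $\cO=\C[[z,w]]$. A function is denoted by the same
letter as its Taylor series at $0$. Conjugation acts on $\cR$ by conjugating
coefficients and exchanging $z$ and $\bar z$. The ring $\cR$ has unique
factorization, and $\cQ$ denotes its field of fractions. We need two
consequences of \eqref{minor}.

\medskip\noindent
{\bf (A)} The linear parts of $\rho_{\bar z_1},\rho_{\bar z_2}$ are linearly
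independent. The same holds for $\xi_1,\xi_2$, which are obtained from them by
an invertible matrix. So each of these pairs is coprime in $\cR$.

\medskip\noindent
{\bf (B)} We may use $(z,\eta_1,\eta_2,\bar z_3,\dots,\bar z_n)$ as variables
in $\cR$, and then $X_j=\p/\p\eta_j$. The Euler operator
$$E=\eta_1X_1+\eta_2X_2$$
multiplies each monomial by its degree in $(\eta_1,\eta_2)$, and $b=E\rho$.
Since $\xi_1=\p\rho/\p\eta_1$ has a nonzero linear part, $\rho$ contains a
quadratic monomial divisible by $\eta_1$. Hence $b$ contains a quadratic
monomial.

\begin{prop}\label{form}
Assume that the CR points of $M$ near $0$ are non-minimal. Then there is
$u\in\cQ$ such that
\begin{equation}\label{integrable}
\omega=\beta+u\alpha\quad\text{satisfies}\quad\omega\wedge d\omega=0 .
\end{equation}
\end{prop}

\begin{proof}
By (B), some second derivative of $b$ is nonzero near $0$. So the open set
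$U=\{b\ne0\}$ is dense near $0$, and by \eqref{levi} it consists of CR points.
On $U$ put $u=a/b$, where $a=-\beta([L,Y])$. Then $\omega$ kills $[L,Y]$, and
\eqref{levi} shows that
$$\ker\omega=(\ker\alpha\cap\ker\beta)\oplus\C\,[L,Y],$$
which has rank $2n-1$.

Let $x\in U$, and let $S\ni x$ be given by non-minimality. Near $x$, the
complexified tangent bundle of $S$ contains $\ker\alpha\cap\ker\beta$. Thus
$L$ and $Y$ are tangent to $S$, and so is $[L,Y]$. Since $\dim S\le2n-1$, this
tangent bundle equals $\ker\omega$. Therefore $\omega$, and with it $d\omega$,
pulls back to zero on $S$. So $d\omega$ vanishes on $\ker\omega_x$, that is,
$\omega\wedge d\omega=0$ at $x$.

The form $\theta=b\beta+a\alpha$ is smooth near $0$, and
$\theta\wedge d\theta=b^2\omega\wedge d\omega=0$ on $U$. Hence the Taylor
series of $\theta\wedge d\theta$ at $0$ vanishes. Dividing by $b^2$ in $\cQ$
gives \eqref{integrable}.
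\end{proof}

\begin{rem}
Non-minimality is used only in this proposition. The proof shows that it
suffices to assume it on an open set of CR points having $0$ in its closure,
as in [HY, Corollary 3.3].
\end{rem}

The next statement holds for formal and for convergent series. It is proved
in \S3 and \S4.

\begin{thm}\label{series}
Let $\rho\in\cR$ vanish to second order and satisfy \eqref{minor}. Suppose
that \eqref{integrable} holds for some $u\in\cQ$. Then there is $g\in\cO$ with
$g(0)=0$, $g_z(0)=0$ and $g_w(0)\ne0$ such that $g(z,\rho)$ is real. If $q$ is
real, $g$ can be taken of the form \eqref{special}.
\end{thm}

\section{Absence of poles, Proof of Theorem \ref{series}---Part I}

Since $\beta=d\rho-\p\rho$, we can write
\begin{equation}\label{A}
\omega=d\rho+\sum_{j=1}^nA_j\,dz_j,\qquad A_j=u\eta_j-\rho_{z_j}\in\cQ .
\end{equation}
Then $d\omega=\sum dA_j\wedge dz_j$, and the component of type $(1,2)$ of
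$\omega\wedge d\omega$ is $\sum\beta\wedge\db A_j\wedge dz_j$. So
\eqref{integrable} gives the tangential Cauchy--Riemann equations
\begin{equation}\label{CR}
\db A_j\wedge\beta=0,\qquad 1\le j\le n .
\end{equation}

\begin{lem}\label{nopole}
The element $u$ belongs to $\cR$. Hence so do $A_1,\dots,A_n$.
\end{lem}

\begin{proof}
Contracting \eqref{CR} with $Y$ gives $YA_j=0$. Put $s=Yu\in\cQ$ and
$H_j=Y\rho_{z_j}\in\cR$. The equations $YA_1=YA_2=0$ read
\begin{equation}\label{basic}
\eta_1s+\xi_2u=H_1,\qquad \eta_2s-\xi_1u=H_2 .
\end{equation}
We eliminate $u$ from them in two ways. First,
$$bs=\xi_1H_1+\xi_2H_2\in\cR .$$
Second, apply $X_1$ to the first equation and $X_2$ to the second, and add:
$$2s+Es+(\xi_2X_1u-\xi_1X_2u)+u\,(X_1\xi_2-X_2\xi_1)=X_1H_1+X_2H_2 .$$
The first bracket is $Yu=s$. The second is $[X_1,X_2]\rho$, which is zero by
(B). Thus
\begin{equation}\label{euler}
(E+3)s=X_1H_1+X_2H_2\in\cR .
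\end{equation}

The operator $E+3$ multiplies each monomial by an integer $\ge3$, so it maps
$\cR$ onto itself, in the convergent case as well. Choose $s_0\in\cR$ with
$(E+3)s_0=(E+3)s$. Since $bs\in\cR$, we have $s-s_0=e/b$ with $e\in\cR$, and
$(E+3)(e/b)=0$ means that
$$b\,Ee-e\,Eb+3be=0 .$$
Suppose $e\ne0$. Grade $\cR$ by the degree in $(\eta_1,\eta_2)$, and let
$e_k$, $b_l$ be the lowest nonzero homogeneous parts of $e$, $b$, of degrees
$k$, $l$. The terms of degree $k+l$ in the last equation give
$$(k-l+3)\,b_l\,e_k=0 .$$
This is impossible, because $k\ge0$ and, by (B), $l\le2$. Hence
$s=s_0\in\cR$.

Now \eqref{basic} shows that $\xi_1u$ and $\xi_2u$ lie in $\cR$. Since $\xi_1$
and $\xi_2$ are coprime, $u\in\cR$.
\end{proof}

\section{Extension of the foliation, Proof of Theorem \ref{series}---Part II}

\begin{lem}\label{extension}
If $F\in\cR$ satisfies $\db F\wedge\beta=0$, then $F=f(z,\rho)$ for a unique
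$f\in\cO$.
\end{lem}

\begin{proof}
Write $\zeta$ for the independent variable $\bar z$. Replacing $\rho$ by
$\rho-\rho(z,0)$ and $w$ by $w-\rho(z,0)$ changes neither $\beta$ nor the
assertion. So we assume, in this proof only, that $\rho(z,0)=0$.

\emph{Uniqueness.} If $f(z,\rho)=0$, applying $\db$ gives $f_w(z,\rho)=0$.
Repeating this and setting $\zeta=0$, we get $\p_w^kf(z,0)=0$ for all $k$.

\emph{Existence.} The hypothesis says that
$F_{\zeta_j}\rho_{\zeta_k}=F_{\zeta_k}\rho_{\zeta_j}$ for all $j,k$. By (A),
$\rho_{\zeta_1}$ divides $F_{\zeta_1}$, and hence $\db F=F_1\beta$ with
$F_1\in\cR$. Applying $\db$ gives $\db F_1\wedge\beta=0$. So we can iterate,
and we obtain $F_0=F,F_1,F_2,\dots$ in $\cR$ with
\begin{equation}\label{chain}
\db F_k=F_{k+1}\beta .
\end{equation}
Define the formal series
$$f(z,w)=\sum_{k\ge0}F_k(z,0)\,\frac{w^k}{k!},$$
and put $R_k=F_k-(\p_w^kf)(z,\rho)$. Then $R_k(z,0)=0$ and
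$\db R_k=R_{k+1}\beta$. Therefore, if all the $R_k$ vanish to order $m$ in
$\zeta$, they all vanish to order $m+1$. So they are zero, and $F=f(z,\rho)$.

\emph{Convergence.} Suppose that $F$ and $\rho$ converge. Choose a polydisc
$\Delta\subset\C^{2n}$ about $0$ on which they are holomorphic and in which
$\{\rho_{\zeta_1}=\rho_{\zeta_2}=0\}$ has codimension two. If $F_k$ is
holomorphic on $\Delta$, then
$$F_{k+1}=\frac{\p_{\zeta_1}F_k}{\rho_{\zeta_1}}
=\frac{\p_{\zeta_2}F_k}{\rho_{\zeta_2}}$$
is holomorphic off that set, hence on $\Delta$ by Riemann's extension theorem.
So every $F_k$ is holomorphic on $\Delta$.

By \eqref{minor}, the linear part of $\rho_{\zeta_1}(z,0)$ involves some
variable $z_i$. Thus, for small $r>0$, this function has no zero on the torus
$$T=\{|z_i|=r,\ \ |z_j|=r^2\ \text{for}\ j\ne i\}.$$
For $z\in T$ the map $t\mapsto\rho(z,(t,0,\dots,0))$ has a local inverse
$\tau_z(w)$ with $\tau_z(0)=0$. By compactness, there is $\delta>0$ such that
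the functions $w\mapsto F(z,(\tau_z(w),0,\dots,0))$, $z\in T$, are holomorphic
and uniformly bounded for $|w|<\delta$. By \eqref{chain}, their $k$-th
derivatives at $w=0$ are $F_k(z,0)$. Cauchy's estimate gives
$$|F_k(z,0)|\le C\,k!\,\delta^{-k}\qquad\text{for } z\in T .$$
By the maximum principle the same bound holds on the polydisc with
distinguished boundary $T$. Hence $f$ converges.
\end{proof}

We use the Frobenius theorem in the following classical form, valid for both
formal and convergent series. If $\Omega=dw+\sum a_j\,dz_j$, with $a_j\in\cO$,
satisfies $\Omega\wedge d\Omega=0$, then there is $f\in\cO$ with $f(0,w)=w$
and $df=f_w\Omega$.

\begin{proof}[Proof of Theorem \ref{series}]
By \eqref{CR} and Lemmas \ref{nopole} and \ref{extension}, we have
$A_j=a_j(z,\rho)$ with $a_j\in\cO$. By \eqref{A}, $\omega$ is the pull-back of
$$\Omega=dw+\sum_{j=1}^na_j(z,w)\,dz_j$$
under $w=\rho$. This pull-back is injective on functions, by the uniqueness in
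Lemma \ref{extension}. It is then injective on forms, because
$dz_1,\dots,dz_n,d\rho$ are linearly independent over $\cQ$. So
$\Omega\wedge d\Omega=0$. Let $f$ be given by the Frobenius theorem, and put
$F=f(z,\rho)$ and $\mu=f_w(z,\rho)$. Then $F(0)=0$, $\mu(0)=1$ and
$dF=\mu\omega$, that is,
$$\db F=\mu\beta,\qquad \p F=\mu u\,\alpha .$$
Conjugating the second equation gives $\db\bar F=\overline{\mu u}\,\beta$.
Hence, for $c\in\C$, the real series $G=cF+\overline{cF}$ satisfies
$$\db G=\big(c\mu+\overline{c\mu u}\big)\beta .$$
By Lemma \ref{extension}, $G=g(z,\rho)$ with $g\in\cO$. Since
$\db G=g_w(z,\rho)\beta$, we get $g_w(0)=c+\overline{c\,u(0)}$. This is
nonzero for $c=1$ or for $c=i$, and we fix such a $c$. As $\alpha$ and $\beta$
vanish at $0$, the series $G$ vanishes to second order. So $g(0)=0$ and
$g_z(0)=0$.

Finally, suppose that $q$ is real. The quadratic part of $G$ is
$\gamma q+P(z)$, where $\gamma=g_w(0)$ and $P$ is the quadratic part of
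$g(z,0)$. Thus $(\Im\gamma)\,q+\Im P=0$. Applying $\p\db$ gives $\Im\gamma=0$,
and then $P=0$. So $g/\gamma$ has the form \eqref{special}.
\end{proof}

\section{Flattening and the local hull, proofs of Theorems \ref{formal},
\ref{holo}, \ref{hull}}

\begin{proof}[Proof of Theorem \ref{formal}]
Apply Proposition \ref{form} and Theorem \ref{series} to the Taylor series of
$\rho$. Let $g_N$ be the Taylor polynomial of degree $N$ of the resulting
formal series $g$. Then $(z,g_N)$ is a local biholomorphism. It maps $M$ to
the graph of $\rho'=g_N(z,\rho)$, whose Taylor series agrees up to degree $N$
with the real series $g(z,\rho)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{holo}]
If the CR points are non-minimal, Proposition \ref{form} and Theorem
\ref{series} give a convergent $g$, and $(z,g)$ flattens $M$.

Conversely, let $h$ be the last component of a flattening map and let $x$ be a
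CR point near $0$. The space $T_xM$ is not a complex hyperplane, so it differs
from $\ker dh_x$. Thus $h|_M$ is a real CR function with nonzero differential
at $x$. Its level set through $x$ is a hypersurface in $M$ tangent to
$T^{(1,0)}M\oplus T^{(0,1)}M$. So $x$ is non-minimal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hull}]
By \eqref{special} we have $G=q+O(|z|^3)$. So $G$ is plurisubharmonic on a
small ball $B\subset\C^{n+1}$ about $0$. Let $K\subset M\cap B$ be a compact
neighborhood of $0$ in $M$. The sets
$$\{(z,w)\in B:\ |\Im w|<\epsilon,\ \ G-\Re w<\epsilon\},\qquad\epsilon>0,$$
are pseudoconvex neighborhoods of $K$ whose intersection is
$\widehat M\cap B$. Hence the hull of $K$ is contained in $\widehat M$.

For the reverse inclusion we use an elliptic direction, as in [FH]. Since
$n\ge2$, there is a unit vector $v$ with $\sum\lambda_jv_j^2=0$, and then
$q(tv)=|t|^2$. After a unitary change of $z=(z_1,z')$ we thus have
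$G(z_1,0)=|z_1|^2+O(|z_1|^3)$. Choose $r>0$, and then $\delta>0$, so small
that on $\{|z_1|\le r,\ |z'|<\delta\}$ the function $G$ is strictly convex in
$z_1$, its graph lies in $K$, and $G>\delta$ where $|z_1|=r$.

Let $(z_1^0,z',s^0)\in\widehat M$ with $|z_1^0|<r$, $|z'|<\delta$ and
$s^0<\delta$. Put $s_*=\min_{|z_1|\le r}G(z_1,z')$ and
$$D_s=\{(z_1,z',s):\ |z_1|\le r,\ G(z_1,z')\le s\},\qquad s_*\le s\le s^0 .$$
The set $D_{s_*}$ is a single point of $K$. For $s>s_*$, the set $D_s$ is a
closed convex disc in a complex line, with boundary in $K$, and the family
depends continuously on $s$. By the continuity principle, every Stein
neighborhood of $K$ contains all the $D_s$. In particular it contains the
point $(z_1^0,z',s^0)\in D_{s^0}$. So the hull of $K$ coincides with
$\widehat M$ near $0$. The remaining assertions are read off from the equation
of $\widehat M$.
\end{proof}

\begin{thebibliography}{LNR}

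\bibitem[Bis]{Bis} E. Bishop, Differentiable manifolds in complex Euclidean
space, Duke Math. J. 32 (1965), 1--21.

\bibitem[DTZ]{DTZ} P. Dolbeault, G. Tomassini and D. Zaitsev, On Levi-flat
hypersurfaces with prescribed boundary, Pure Appl. Math. Q. 6 (2010),
725--753.

\bibitem[FH]{FH} H. Fang and X. Huang, Flattening a non-degenerate CR singular
point of real codimension two, Geom. Funct. Anal. 28 (2018), 289--333;
arXiv:1703.09135.

\bibitem[GS]{GS} X. Gong and L. Stolovitch, A survey on normal forms of real
submanifolds with CR singularity, arXiv:2605.13157 (2026).

\bibitem[HK]{HK} X. Huang and S. G. Krantz, On a problem of Moser, Duke Math.
J. 78 (1995), 213--228.

\bibitem[HY]{HY} X. Huang and W. Yin, Flattening of CR singular points and
analyticity of local hull of holomorphy, arXiv:1210.5146 (2012).

\bibitem[HY1]{HY1} X. Huang and W. Yin, Flattening of CR singular points and
analyticity of the local hull of holomorphy I, Math. Ann. 365 (2016),
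381--399.

\bibitem[HY2]{HY2} X. Huang and W. Yin, Flattening of CR singular points and
analyticity of the local hull of holomorphy II, Adv. Math. 308 (2017),
1009--1073.

\bibitem[KW]{KW} C. Kenig and S. Webster, The local hull of holomorphy of a
surface in the space of two complex variables, Invent. Math. 67 (1982), 1--21.

\bibitem[Le]{Le} J. Lebl, Extension of Levi-flat hypersurfaces past CR
boundaries, Indiana Univ. Math. J. 57 (2008), 699--716.

\bibitem[LNR]{LNR} J. Lebl, A. Noell and S. Ravisankar, A CR singular analogue
of Severi's theorem, Math. Z. 299 (2021), 1607--1629; arXiv:1909.04752.

\bibitem[MW]{MW} J. Moser and S. Webster, Normal forms for real surfaces in
$\C^2$ near complex tangents and hyperbolic surface transformations, Acta
Math. 150 (1983), 255--296.

\end{thebibliography}

\end{document}
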